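# Quasisymmetric maps of Liouville quantum gravity are conformal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every quasisymmetric map between open subsets of two Liouville quantum gravity (LQG) surfaces is conformal or anticonformal, however the surfaces are coupled. Such a map can exist only if the two parameters $\gamma\in(0,2]$ agree. We deduce that the Miller–Tian rigidity theorems for the Brownian sphere hold for LQG surfaces with any $\gamma\in(0,2]$, and for all maps of pointwise finite dilatation. The main new tool is the sharp large deviation rate for the LQG metric to contain a long, narrow valley.

## 1. Introduction

An *embedding* is a homeomorphism onto its image. An embedding $f$ between metric spaces is *quasisymmetric* (QS) if, for some homeomorphism $\eta$ of $[0,\infty)$,
$$\frac{D_2(f(x),f(y))}{D_2(f(x),f(z))}\le\eta\Big(\frac{D_1(x,y)}{D_1(x,z)}\Big)\qquad\text{for all distinct }x,y,z.$$
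The *dilatation* of an embedding at $x$ is
$$H_f(x)=\limsup_{r\to0}\frac{\sup\{D_2(f(x),f(z)):D_1(x,z)\le r\}}{\inf\{D_2(f(x),f(z)):D_1(x,z)\ge r\}}.$$
A QS map has $H_f\le\eta(1)$. The words "conformal" and "quasiconformal" always refer to the complex structure of the plane.

### Previous results

Miller and Tian [MT] proved that, almost surely, two independent Brownian spheres are not QS equivalent, and a Brownian sphere has no nontrivial QS automorphism. For arbitrarily coupled Brownian surfaces, they proved that QS maps are $K$-quasiconformal with $K$ depending on $\eta$. That proof uses the Markov property of metric balls, which is special to the Brownian case $\gamma=\sqrt{8/3}$.

Exact conformality was known for isometries. The metric determines the conformal structure for $\gamma=\sqrt{8/3}$ by [MS, GMS, MT], and for $\gamma\in(0,2)$ by Gwynne and Sung [GS], building on [AFS]. It was also known that these metrics are not doubling [Tr, Hu], and that the Brownian sphere has conformal dimension two [MT2].

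### New results

Let $h$ be the whole-plane Gaussian free field (GFF) with zero average on the unit circle. For $\gamma\in(0,2]$, let $D_h$ be its LQG metric and let $\xi=\xi(\gamma)$ be the Weyl scaling exponent.

Let $\mathsf h$ be a random distribution on a fixed domain $\Omega\subset\mathbb C$. Suppose that for each open $V\Subset\Omega$ we can write, on an extended probability space,
$$\mathsf h|_V=(h^V+g^V)|_V,$$
where $g^V$ is a random continuous function and the law of $h^V$ is absolutely continuous with respect to that of $h$. We then call $(\Omega,D_{\mathsf h})$ a *$\gamma$-LQG surface*. Its metric is defined by locality and Weyl scaling [GM, Remark 1.5].

Examples are the whole-plane and zero-boundary GFFs and, for $\gamma<2$, the unit-area LQG sphere with its marked points $0,1,\infty$ removed [BGS, Lemma 2.4]. For $\gamma=\sqrt{8/3}$ this sphere is the Brownian sphere [MS, GM].

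**Theorem A.** Let $\gamma_1,\gamma_2\in(0,2]$, and let $(\Omega_i,D_i)$ be $\gamma_i$-LQG surfaces, coupled in any way. Almost surely, the following holds for every nonempty connected open $U\subset\Omega_1$. Every QS embedding $(U,D_1)\to(\Omega_2,D_2)$ is conformal or anticonformal, and no such embedding exists if $\gamma_1\ne\gamma_2$.

Thus the constant $K(\eta)$ of [MT] can be taken to be $1$, and both the conformal structure and $\gamma$ are QS invariants. One cannot conclude that the map is an isometry, since adding a continuous function to the field changes the metric in a locally bi-Lipschitz way.

**Theorem B.** Let $(\Omega_i,D_i)$ be $\gamma_i$-LQG surfaces, with $\gamma_i\in(0,2]$.

1. Suppose that the surfaces are independent, or that $\gamma_1\neq\gamma_2$. Almost surely, every embedding $f$ of an open set $U\subset\Omega_1$ into $\Omega_2$ has $H_f=\infty$ on a residual subset of $U$.
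2. Almost surely, every embedding $f$ of an open set $U\subset\Omega_1$ into $\Omega_1$ has $H_f=\infty$ on a residual subset of $\{x\in U:f(x)\ne x\}$.

**Corollary C.** Let $\mathcal S_1,\mathcal S_2$ be unit-area LQG spheres with parameters $\gamma_1,\gamma_2\in(0,2)$, for example Brownian spheres, coupled in any way. Almost surely:

1. Every QS homeomorphism $\mathcal S_1\to\mathcal S_2$ is a Möbius map or the complex conjugate of one.
2. If the spheres are independent or $\gamma_1\ne\gamma_2$, no homeomorphism between them has finite dilatation on a non-meagre set.
3. The identity is the only homeomorphism of $\mathcal S_1$ whose dilatation is finite at every point.

Parts 2 and 3 contain the two main theorems of [MT]. The key to Theorem A is the following estimate.

**Theorem D.** Let $W_L=(-1,L+1)\times(-1,1)$. For each $t\in(0,1/2)$, as the integer $L\to\infty$,
$$-\log\mathbb P\big[D_h(0,L)\le t\,D_h(0,\partial W_L)\big]\ \sim\ I(L):=\frac{L\log^2L}{2\pi\xi^2}.$$

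A QS map changes $t$, which does not affect the rate. A nonconformal derivative multiplies $L$ by a constant, which does.

From [MT] we take the plan of first proving quasiconformality and then zooming in at a point of differentiability. The three-point obstruction in Lemma 7.1 is also adapted from there.

## 2. Preliminaries

### 2.1 Cited facts

Put $Q=2/\gamma+\gamma/2\ge2$. The number $\xi$ determines $Q$ [DG1, §1.2], and hence $\gamma$. The following properties are proved in [DDDF, GM] for $\gamma<2$ and in [DG1, DG2] for $\gamma=2$.

* **(F1)** Almost surely, $D_h$ is a length metric inducing the Euclidean topology.
* **(F2)** For each open $V$, the internal metric $D_h(\cdot,\cdot;V)$ is determined by $h|_V$.
* **(F3)** Almost surely, for all continuous $g$, the metric $D_{h+g}$ is obtained by weighting $D_h$-length by $e^{\xi g}$.
* **(F4)** For each similarity $\psi(z)=az+b$, almost surely $D_h(\psi\,\cdot,\psi\,\cdot)=D_{h\circ\psi+Q\log|a|}$.

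We also use [DFGPS, Proposition 3.1] and [Pf, Proposition 1.8]:

* **(F5)** If $K_1,K_2$ are disjoint nondegenerate continua in a domain $V$, then $D_h(K_1,K_2;V)$ has finite moments of all real orders.

Near any point of $V$, a length metric agrees with its internal metric on $V$. So for an LQG surface we have:

**(★)** Every point of $V$ has a neighbourhood on which $D_{\mathsf h}$ and $D_{h^V}$ are bi-Lipschitz equivalent.

Write $\|g\|_\nabla^2=\frac1{2\pi}\int|\nabla g|^2$. For bounded, compactly supported $\phi$ of mean zero,
$$\operatorname{Var}(h,\phi)=\sup\Big\{\Big(\int\phi g\Big)^2:g\in C_c^\infty,\ \|g\|_\nabla\le1\Big\}.\tag{1}$$

Call a random variable *$V$-local* if it is determined by $h|_V$ modulo additive constants. By (F2) and (F3), this holds for any function of $D_h(\cdot,\cdot;V)$ that is unchanged when the metric is multiplied by a constant.

### 2.2 Decoupling

**Lemma 2.1.** Let $V'$ be a bounded Lipschitz domain, let $V\Subset V'$ be open, and let $m\ge1$. There is $p\in[1,\infty)$ with the following property. Suppose that $\psi_1,\dots,\psi_n$ are similarities, that no point lies in more than $m$ of the sets $\psi_i(V')$, and that $F_i\ge0$ is $\psi_i(V)$-local. Then
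$$\mathbb E\prod_iF_i\le\prod_i(\mathbb EF_i^p)^{1/p}.$$

*Proof.* Let $\phi_i\in C_c^\infty(\psi_i(V))$ have mean zero, and put $s_i^2=\operatorname{Var}(h,\phi_i)$. Fix $\theta\in C_c^\infty(V')$ equal to $1$ on $V$. For $g\in C_c^\infty$, let $\bar g_i$ be its mean on $\psi_i(V')$. By (1), the Poincaré inequality and scaling,
$$\Big|\int\phi_ig\Big|\le s_i\,\|(\theta\circ\psi_i^{-1})(g-\bar g_i)\|_\nabla\le Cs_i\,\|\nabla g\|_{L^2(\psi_i(V'))}.$$
Summing, and using Cauchy–Schwarz and (1), gives
$$\operatorname{Var}\sum_i(h,\phi_i)\le p\sum_i\operatorname{Var}(h,\phi_i),\qquad p=p(V,V',m).$$

Now apply [CDP, Theorem 1(i)]. It states that if the covariance matrix of a centred Gaussian vector $(Z_1,\dots,Z_n)$, with vector blocks $Z_i$, is at most $p$ times its block diagonal part, then $\mathbb E\prod F_i(Z_i)\le\prod\|F_i(Z_i)\|_p$ for all $F_i\geq 0$. This proves the lemma when each $F_i$ depends on finitely many test functions. Martingale convergence extends it to bounded $F_i$, and monotone convergence to all $F_i$. ∎

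### 2.3 Squares

Squares are closed and axis-parallel, and $\lambda S$ is the concentric dilate of $S$. For a length metric $D$ on $\mathbb C$ inducing the Euclidean topology, define:

* $a(S)$, the infimum of the lengths of Jordan curves in $\operatorname{int}(3S)\setminus2S$ that surround $2S$;
* $b(S)=D(2S,\partial(7S))$ and $c(S)=D(2S,\partial(3S))$;
* $Y(S)=\log\big(1+(2a(S)+b(S))/c(S)\big)$.

Fix a curve $\Gamma(S)$ as in the definition of $a(S)$, of length at most $2a(S)$. If $S$ and $S'$ share a side, then $\Gamma(S)$ meets $\Gamma(S')$. Indeed, the regions they bound overlap, and neither contains the other.

Now let $D=D_h$. For $S$ of side $\delta$, let $h(S)$ be the average of $h$ over $S$, and put $w(S)=\delta^{\xi Q}e^{\xi h(S)}$. Let $X(S)$ be the least $X\ge0$ such that
$$2a(S)+b(S)\le e^{X}w(S),\qquad c(S)\ge e^{-X}w(S).\tag{2}$$

By (F3) and (F4), the laws of $X(S)$ and $Y(S)$ do not depend on $S$. By (F5), $X(S)$ has all exponential moments; here $a(S)$ is bounded by the sum of the lengthwise crossing distances of four overlapping rectangles. Since $Y\le2X+\log2$, so does $Y(S)$.

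Finally, $X(S)$ is $\operatorname{int}(8S)$-local, and $Y(S)$ is $(\operatorname{int}(8S)\setminus\frac32S)$-local.

## 3. The cost of a valley

Let $\Sigma=\{|\operatorname{Im}z|<1\}$. For integers $L\geq 1$ and $t\in(0,1)$, define two sets of metrics:
$$\mathcal A(L,t)=\{D:D(0,L)\le t\,D(0,\partial W_L)\},$$
$$\mathcal B(L)=\{D:\ \exists\, z,z'\in\Sigma\text{ with }\operatorname{Re}z\le0,\ \operatorname{Re}z'\ge L,\ 2D(z,z')<D(z,\partial\Sigma)\}.$$
Both are Borel, since $z,z'$ may be taken rational. Both are invariant under multiplying $D$ by a constant. For $t<1/2$ we have $\mathcal A(L,t)\subset\mathcal B(L)$, so Theorem D follows from the next two propositions. Write $\ell=\log L$.

**Proposition 3.1.** $\mathbb P[D_h\in\mathcal B(L)]\le e^{-(1-o(1))I(L)}$.

*Proof.* Fix $\varepsilon\in(0,1/10)$ and put $\delta=1/\lceil\ell^3\rceil$. Divide $[0,L]\times[-1,1]$ into squares of side $\delta$. They form $n=L/\delta$ columns of $2/\delta$ squares each.

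*Step 1: few columns are bad.* Call a square bad if $X(S)>\varepsilon\ell$. This has probability $q=O(1/L)$. Call a column bad if it contains a bad square. Apply Lemma 2.1 with the sets $\operatorname{int}(8S)\Subset\operatorname{int}(9S)$, and take a union bound over the choice of columns and of one square in each. For large $L$,
$$\mathbb P[\text{at least }\varepsilon n\text{ columns are bad}]\le2^n\big(2\delta^{-1}q^{1/p}\big)^{\lceil\varepsilon n\rceil}\le e^{-n}\le e^{-L\ell^3}.\tag{3}$$
This is negligible. In Step 2 we assume that $D_h\in\mathcal B(L)$ and that fewer than $\varepsilon n$ columns are bad.

*Step 2: the field dips in most columns.* Take a path $P$ from $z$ to $z'$ of length $\lambda<D_h(z,\partial\Sigma)/2$. Then $P\subset\Sigma$ and $D_h(P,\partial\Sigma)>\lambda$.

Let $t_j$ be the first time that $P$ hits the vertical midline of column $j$, and let $S_j$ be a square of that column containing $P(t_j)$. For $j\le n-2$, the path $P[t_j,t_{j+2}]$ starts in $S_j$ and leaves $3S_j$. Hence
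$$\sum_{j\le n-2}c(S_j)\le2\lambda .$$
For large $L$, at least $(1-3\varepsilon)n$ columns are therefore not bad and satisfy $c(S_j)\le2\lambda/(\varepsilon n)$. In such a column, (2) gives
$$w(S_j)\le2L^\varepsilon\lambda/(\varepsilon n).$$

Consider the curves $\Gamma(S)$ as $S$ runs from $S_j$ to the top of this column. Their union is connected and meets both $P$ and $\partial\Sigma$, so their total length exceeds $\lambda$. By (2), some square $S_j^+$ at or above $S_j$ satisfies
$$w(S_j^+)\ge\delta L^{-\varepsilon}\lambda/2 .$$
The same holds for some square $S_j^-$ at or below $S_j$. Since $n\delta=L$, we get $w(S_j^\pm)/w(S_j)\ge\varepsilon L^{1-2\varepsilon}/4$. Thus, for large $L$,
$$h(S_j^\pm)-h(S_j)\ge(1-3\varepsilon)\ell/\xi .$$

Define
$$\Phi=\max\sum_{j=1}^n\delta\,\big(h(S_j^+)+h(S_j^-)-2h(S_j)\big).$$
The maximum is over all choices of three squares $S_j^-,S_j,S_j^+$ in each column, ordered from bottom to top, with coincidences allowed. Taking three equal squares in the remaining columns, we have shown that
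$$\Phi\ge2(1-3\varepsilon)^2L\ell/\xi.\tag{4}$$

*Step 3: Gaussian concentration.* Each column contributes $\delta$ times the maximum of at most $(2/\delta)^3$ centred Gaussians of variance $O(\log\delta^{-1})$. Hence $\mathbb E\Phi=O(L\log\ell)=o(L\ell)$.

Let $g$ be smooth, and let $S'$ lie directly above $S$. The averages of $g$ satisfy
$$\delta\,(g(S')-g(S))=\int\tau\,\partial_yg,$$
where $\tau$ is the vertical tent function on $S\cup S'$ that equals $1$ on the common side. The tents of a column sum to at most $1$. So each sum in the definition of $\Phi$, evaluated on $g$, equals $\int\vartheta\,\partial_yg$ for some $\vartheta$ supported in $[0,L]\times[-1,1]$ with $|\vartheta|\le1$. By (1) and Cauchy–Schwarz, each such sum has variance at most $2\pi\cdot2L$.

By the Borell–TIS inequality, the probability of (4) is at most
$$\exp\Big(-\frac{\big(2(1-3\varepsilon)^2L\ell/\xi-\mathbb E\Phi\big)^2}{8\pi L}\Big)=e^{-((1-3\varepsilon)^4-o(1))I(L)}.$$
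Add (3) and let $\varepsilon\to0$. ∎

**Proposition 3.2.** For each fixed $t\in(0,1)$, $\mathbb P[D_h\in\mathcal A(L,t)]\ge e^{-(1+o(1))I(L)}$.

*Proof.* Fix $\varepsilon<1/10$ with $1/\varepsilon$ an integer. Constants may depend on $\varepsilon$. Divide $\overline{W_L}$ into a family $\mathcal Q$ of squares of side $\varepsilon$, and let $\mathcal R\subset\mathcal Q$ be the row that fills $[0,L]\times[0,\varepsilon]$.

*Step 1: flattening the field.* Put $m_j=\lfloor h([j,j+1]\times[0,1])\rfloor$ for $0\le j\le L$. These variables have Gaussian tails with variance parameter $O(\ell)$, and differences of nearby averages have bounded variance. So for large $C$ the following hold with probability tending to $1$.

* (a) $|m_j|\le C\ell$ and $|m_{j+1}-m_j|\le C\sqrt\ell$ for all $j$. Also $|h(S)-m_j|\le C\sqrt\ell$ whenever $S\in\mathcal Q$ is within distance $3$ of the point $j$.
* (b) $X(S)\le\varepsilon\ell/4$ for all $S\in\mathcal Q$.
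* (c) If $z\in\{0,L\}$ and $z\in S\in\mathcal R$, then $D_h(z,\partial(3S))<L^{\varepsilon/4}w(S)$.

Here (a) and (b) are union bounds over $O(L)$ variables. Condition (c) concerns two finite ratios whose laws do not depend on $L$.

Condition (a) allows only $e^{O(L\log\ell)}$ integer sequences. So there is a deterministic sequence such that the event $E$, that (a)–(c) hold and $(m_j)$ equals this sequence, has
$$\mathbb P[E]\ge e^{-O(L\log\ell)}.$$

Let $m(x)$ be the piecewise linear interpolation of this sequence, extended by constants outside $[0,L]$. Let $\theta:\mathbb C\to[0,1]$ be $\ell^{-1/2}$-Lipschitz, equal to $1$ within distance $1$ of $W_L$, and zero beyond distance $1+\sqrt\ell$. Put
$$g_0(z)=-m(\operatorname{Re}z)\,\theta(z).$$
Then $|\nabla g_0|=O(\sqrt\ell)$, and $g_0$ is supported on a set of area $O(L\sqrt\ell)$. Hence $\|g_0\|_\nabla^2=O(L\ell^{3/2})$.

On $E$ we have $g_0=-h(S)+O(\sqrt\ell)$ throughout $3S$, for every $S\in\mathcal Q$. So for large $L$, the following hold on $E$ in the metric $D_{h+g_0}$:

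* each $\Gamma(S)$ has length at most $L^{\varepsilon/2}$;
* the points $0$ and $L$ are joined to the first and last curves of the row $\mathcal R$, inside the corresponding squares $3S$, by paths of length at most $L^{\varepsilon/2}$;
* every path from $2S$ to $\partial(3S)$ has length at least $L^{-\varepsilon/2}$.

*Step 2: raising the banks.* Put $\mu=(1+2\varepsilon)\ell/\xi$. Let $g_1$ be the function of the sup-norm distance to $[0,L]$ that is $0$ up to distance $2\varepsilon$, equals $\mu$ beyond distance $1-2\varepsilon$, and is linear in between.

The function $g_1$ vanishes on $3S$ for $S\in\mathcal R$. It equals $\mu$ on $3S$ whenever $S\in\mathcal Q$ touches $\partial W_L$. So on $E$, the metric $D'=D_{h+g_0+g_1}$ satisfies
$$D'(0,L)\le(L/\varepsilon+2)L^{\varepsilon/2},\qquad D'(0,\partial W_L)\ge e^{\xi\mu}L^{-\varepsilon/2}=L^{1+3\varepsilon/2}.$$
Hence $D'\in\mathcal A(L,t)$ on $E$, for large $L$.

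The function $g=g_0+g_1-\mu$ is deterministic, Lipschitz and compactly supported. Since $\|g_1\|_\nabla^2\le\mu^2(2L+4)/(2\pi(1-4\varepsilon)^2)$, we have
$$\tfrac12\|g\|_\nabla^2\le(1+o(1))\frac{(1+2\varepsilon)^2}{(1-4\varepsilon)^2}\,I(L).$$
Apply the Cameron–Martin formula to the field modulo constants. The density of the shifted law has $L^{1+\varepsilon}$ norm $e^{\varepsilon\|g\|_\nabla^2/2}$. Hölder's inequality therefore gives
$$\mathbb P[D_h\in\mathcal A(L,t)]\ge\mathbb P[E]^{(1+\varepsilon)/\varepsilon}\,e^{-(1+\varepsilon)\|g\|_\nabla^2/2}.$$
Let $L\to\infty$ and then $\varepsilon\to0$. ∎

## 4. Typical metrics

We now list almost sure properties of a single metric. The rest of the proof of Theorem A is deterministic, which is why the coupling plays no role.

Let $D$ be a length metric on $\mathbb C$ inducing the Euclidean topology. For $x\in\mathbb C$, let $S_k$ be the closure of the half-open dyadic square of side $2^{-k}$ that contains $x$. Then
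$$3S_{k+1}\subset2S_k,\qquad3S_{k-1}\subset7S_k,\qquad B(x,2^{-k-1})\subset2S_k\subset3S_k\subset B(x,3\cdot2^{-k}),\tag{5}$$
where $B(x,r)$ is the open Euclidean disc. Put
$$d_k=D(x,\partial(3S_k)),\quad u_k=-\log d_k,\quad Y_k=Y(S_k),\quad\Gamma_k=\Gamma(S_k),\quad\sigma_x(z)=-\log D(x,z).$$

Every path from $x$ to $\partial(3S_k)$ meets $\Gamma_k$, and so does every path from $2S_k$ to $\partial(7S_k)$. Therefore
$$d_k\le d_{k-1}\le d_k+2a(S_k)+b(S_k).\tag{6}$$
Similarly, $d_{k+1}\le D(x,\cdot)\le d_k+2a(S_k)$ on $\Gamma_k$. Since $d_k\ge c(S_k)$, it follows that
$$0\le u_k-u_{k-1}\le Y_k,\qquad u_k-Y_k\le\sigma_x\le u_{k+1}\ \text{ on }\Gamma_k.\tag{7}$$

Call $D$ *$\gamma$-typical* if the following three conditions hold.

* **(T1)** For every $\varepsilon>0$ there is $K=K(\varepsilon)$ such that, for every $x$,
$$\limsup_{n\to\infty}\frac1n\sum_{k=1}^nY_k\mathbf 1_{\{Y_k>K\}}\le\varepsilon.$$
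* **(T2)** There are $\chi>0$ and a set $N$ of zero Euclidean one-dimensional Hausdorff measure such that $\liminf_k u_k/k\ge\chi$ for all $x\notin N$.
* **(T3)** For Lebesgue-almost every $x$, the following holds for all nonzero $v\in\mathbb Q[i]$ and all $\mathcal E$ of the form $\mathcal B(L)$ or $\mathcal A(L,t)$ with $t$ rational. The set of $k\ge1$ for which
$$D(x+2^{-k}v\,\cdot\,,\,x+2^{-k}v\,\cdot)\in\mathcal E$$
has asymptotic density $\mathbb P_\gamma[\mathcal E]:=\mathbb P[D_h\in\mathcal E]$.

**Proposition 4.1.** Almost surely, $D_h$ is $\gamma$-typical.

*Proof.* (T1). The set $\operatorname{int}(9S_k)\setminus\frac54S_k$ lies in $\{2^{-k-3}\le|z-x|\le2^{-k+3}\}$. These sets thus have bounded overlap, and Lemma 2.1 applies to functions of the $Y_k$ with a fixed $p$. By dominated convergence, we can choose $K$ with
$$\mathbb E\exp\big(3p\,\varepsilon^{-1}Y\mathbf 1_{\{Y>K\}}\big)\le2^p.$$
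For fixed $x$, the sum in (T1) then exceeds $\varepsilon n$ with probability at most $2^ne^{-3n}$. The sum depends only on $S_n$, which has $4^n$ possible values in each unit square. Since $8<e^3$, the Borel–Cantelli lemma applies.

(T2). Call a dyadic square of side $\delta\le 1$ heavy if $2a(S)+b(S)>\delta^{\xi/4}$. Since $Q\ge2$, a heavy square satisfies $h(S)>\frac32\log\delta^{-1}$ or $X(S)>\frac\xi4\log\delta^{-1}$. In a bounded region, $\operatorname{Var}h(S)=\log\delta^{-1}+O(1)$, so a square is heavy with probability $O(\delta^{9/8})$.

The expected sum of the side lengths of all heavy squares in the region is thus $O(\sum_k2^{-k/8})$, which is finite. Hence the set $N$ of points lying in infinitely many heavy squares has zero length. For $x\notin N$, summing (6) gives $d_k=O(2^{-k\xi/4})$.

(T3). Fix $x$ and $v$. By (F3) and (F4), the $k$-th event is a fixed function of $h(x+2^{-k}v\,\cdot)$ modulo constants. Dilation preserves the law of the GFF modulo constants. It is mixing, because the field is Gaussian and, for mean-zero test functions,
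$$\iint\log|z-2^{-k}z'|\,\phi(z)\tilde\phi(z')\,dz\,dz'\longrightarrow0.$$
Birkhoff's theorem and Fubini's theorem finish the proof. ∎

## 5. Quasisymmetric maps are quasiconformal

We distinguish two kinds of metric scales $s>0$ at a point $x$.

* The scale $s$ is *$T$-framed* if, for some $k$, we have $|\sigma_x-s|\le T$ on $\Gamma_k\cup\Gamma_{k+5}$.
* The scale $s$ is *$(T,M)$-round* if there is $\rho>0$ such that every Jordan curve that surrounds $x$, and on which $|\sigma_x-s|\le T$, lies in $\{\rho\le|z-x|\le M\rho\}$.

The upper density of $E\subset(0,\infty)$ is $\limsup_{R\to\infty}|E\cap(0,R]|/R$.

**Lemma 5.1.** Let $D$ be typical. The following hold at all $x\notin N$, with constants independent of $x$.

1. There is $T_0$ such that every $s$ outside a set of upper density at most $1/2$ is $T_0$-framed.
2. For all $T,\beta>0$ there is $M$ such that every $s$ outside a set of upper density at most $\beta$ is $(T,M)$-round.

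*Proof.* Let $K=K(\varepsilon)$. By (T2), the number of $k\geq 0$ with $u_k\le R+O(1)$ is at most $(1+o(1))R/\chi$.

(1) Let $s\in[u_{k-1},u_k)$. If $Y_k,\dots,Y_{k+6}\le K$, then $s$ is $7K$-framed by (7). Otherwise
$$u_k-u_{k-1}\le Y_k\le\sum_{i=k}^{k+6}Y_i\mathbf 1_{\{Y_i>K\}}.$$
By (T1), the intervals of this second kind have upper density at most $7\varepsilon/\chi$. Take $\varepsilon=\chi/14$.

(2) For large $s$, let $i$ be the last index with $u_i<s-T$, and let $j$ be the first index with $u_j>s+T+K$. Let $J$ be a Jordan curve surrounding $x$ on which $|\sigma_x-s|\le T$. Then $D(x,\cdot)<d_i$ on $J$, so $J\subset3S_i$.

Suppose that $Y_j\le K$. By (7), $\Gamma_j$ lies in the open metric ball $\{\sigma_x>s+T\}$. This ball is connected, contains $x$, and misses $J$. So $J$ surrounds $\Gamma_j$, and hence surrounds $2S_j$. By (5), $s$ is $(T,6\cdot2^{j-i})$-round.

The scales $s$ with a given value of $j$ form an interval of length at most $Y_j$. So those with $Y_j>K$ have upper density at most $\varepsilon/\chi$. Moreover,
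$$j-i-1=\#\{k:s-T\le u_k\le s+T+K\},$$
and the integral of this quantity over $s\le R$ is at most $(1+o(1))(2T+K)R/\chi$. So the scales with $j-i-1\ge m$ have upper density at most $(2T+K)/(m\chi)$. Choose $\varepsilon$ small, then $m$ large, and put $M=6\cdot2^m$. ∎

The next lemma is a variant of the criteria of Heinonen–Koskela [HK] and Kallunki–Koskela [KK]. We prove it because we need exceptional sets in both the source and the target. In this lemma, diameter, length and area $|\cdot|$ are Euclidean. Quasiconformal maps may reverse orientation.

**Lemma 5.2.** Let $f$ embed a disc $B$ into $\mathbb C$, and let $N_1,N_2$ have zero length. Suppose there is $H$ such that every $x\in G:=B\setminus(N_1\cup f^{-1}(N_2))$ admits arbitrarily small $r$ with
$$\big(\operatorname{diam}f(B(x,5r))\big)^2\le H\,|f(B(x,r))|.\tag{8}$$
Then $f$ is quasiconformal.

*Proof.* Let $V\Subset V'\Subset B$ be discs, and let $\varepsilon>0$. By the $5r$-covering lemma, there are disjoint discs $B_i\subset V'$, of radii $r_i<\varepsilon$ and satisfying (8), such that the $5B_i$ cover $G\cap V'$. Put
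$$\rho=\sum_ir_i^{-1}\operatorname{diam}f(5B_i)\,\mathbf 1_{6B_i}.$$
We use Bojarski's inequality $\|\sum a_i\mathbf 1_{6B_i}\|_2\le C\|\sum a_i\mathbf 1_{B_i}\|_2$ for $a_i\ge0$, which follows by duality from the maximal theorem. With (8), it gives $\int\rho^2\le CH|f(V')|$.

Fix a unit vector $e$ and $0<t<\operatorname{dist}(V,\partial V')$. For almost every $z\in V$, the segment $[z,z+te]$ misses $N_1$. Its image is then a continuum covered by $N_2$ and by those $f(5B_i)$ for which $5B_i$ meets the segment. Since $N_2$ has zero length,
$$|f(z+te)-f(z)|\le\sum_{5B_i\cap[z,z+te]\neq\emptyset}\operatorname{diam}f(5B_i)\le\int_0^{t+\varepsilon}\rho(z+se)\,ds.$$
Taking $L^2$ norms and letting $\varepsilon\to0$ gives
$$\|f(\cdot+te)-f\|_{L^2(V)}^2\le CH\,t^2\,|f(V')|.$$
So $f\in W^{1,2}_{\rm loc}$. Letting $V\uparrow V'$, we get $\int_{V'}\|Df\|^2\le C'H|f(V')|$ for every disc $V'\Subset B$.

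By the Gehring–Lehto theorem, $f$ is differentiable almost everywhere. At such points, $|f(B(x,r))|/(\pi r^2)\to|\det Df(x)|$. Hence $\|Df\|^2\le C'H|\det Df|$ almost everywhere. This is the analytic definition of quasiconformality. ∎

**Proposition 5.3.** Let $D_i$ be $\gamma_i$-typical, and let $B$ be a disc. Every QS embedding $f:(B,D_1)\to(\mathbb C,D_2)$ is quasiconformal.

*Proof.* Let $N_i$ be the exceptional sets from (T2). Fix $x\in B\setminus N_1$ with $y=f(x)\notin N_2$. Quantities at $x$ refer to $D_1$, and those at $y$ to $D_2$.

A QS embedding of a connected space has a distortion function $C\max(t^\alpha,t^{1/\alpha})$ with $\alpha\in(0,1]$ [He, Theorem 11.3]. So there is $C_0$, independent of $x$, such that for all $z,z'\in B\setminus\{x\}$,
$$\alpha|\sigma_x(z)-\sigma_x(z')|-C_0\le|\sigma_y(f(z))-\sigma_y(f(z'))|\le\alpha^{-1}|\sigma_x(z)-\sigma_x(z')|+C_0.\tag{9}$$

Take $T_0$ from Lemma 5.1(1) for $D_1$, and put
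$$\Delta=(C_0+2)/\alpha,\qquad T=T_0/\alpha+C_0+1,\qquad\beta=\alpha/(20\Delta).$$
Take $M$ from Lemma 5.1(2) for $D_2$. For each large $s$, choose $z_s\in B$ with $\sigma_x(z_s)=s$, and put $\varphi(s)=\sigma_y(f(z_s))$. By continuity, $\varphi(s)\to\infty$.

Fix any large $s_0$. For large $R$, the $T_0$-framed scales at $x$ in $[s_0,R]$ have measure at least $2R/5$. They therefore contain a $\Delta$-separated set with at least $R/(5\Delta)$ elements. By (9), the corresponding intervals $[\varphi(s),\varphi(s)+1]$ are disjoint and lie in $[0,2R/\alpha]$. They fill at least a fraction $2\beta$ of it. So for large $R$, one of them contains a scale $s'$ that is $(T,M)$-round at $y$.

Let $\Gamma_k,\Gamma_{k+5}$ frame the corresponding $s$. By (7), $k$ is arbitrarily large if $s_0$ is large enough. The curves $f(\Gamma_k)$ and $f(\Gamma_{k+5})$ surround $y$, and $|\sigma_y-s'|\le T$ on both by (9). So both lie in one annulus $\{\rho\le|z-y|\le M\rho\}$.

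Put $r=3\cdot2^{-k-5}$. By (5), $B(x,r)$ contains $\Gamma_{k+5}$, and $\Gamma_k$ surrounds $B(x,5r)$. Hence
$$B(y,\rho)\subset f(B(x,r))\subset f(B(x,5r))\subset B(y,M\rho).$$
This gives (8) with $H=2M^2$, and Lemma 5.2 applies. ∎

## 6. Proof of Theorem A

**Theorem 6.1.** Let $D_i$ be $\gamma_i$-typical, let $B$ be a disc, and let $f:(B,D_1)\to(\mathbb C,D_2)$ be a QS embedding. Then $\gamma_1=\gamma_2$, and $f$ is conformal or anticonformal.

*Proof.* By Proposition 5.3, $f$ is quasiconformal. So it has an invertible derivative almost everywhere, and $f^{-1}$ preserves Lebesgue null sets [AIM, Chapter 3]. Thus almost every $x\in B$ has the following properties: $A=Df(x)$ exists and is invertible, (T3) holds for $D_1$ at $x$, and (T3) holds for $D_2$ at $y=f(x)$. Fix such an $x$. Also fix a rational $t\in(0,1)$ with $\eta(t)<1/2$.

For nonzero $v\in\mathbb Q[i]$, put
$$\kappa=\frac{|Av|^2}{|v|^2\,|\det A|}.$$
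The real-linear map $\Lambda(z)=\kappa\,A(vz)/(Av)$, where the quotient is of complex numbers, has $\Lambda(1)=\kappa$ and $|\det\Lambda|=\kappa$. Hence $|\operatorname{Im}\Lambda(z)|=|\operatorname{Im}z|$.

Fix $\kappa'\in(0,\kappa)$ and a large integer $L$. Enlarge the complex number $Av/\kappa$ slightly and approximate it by some $\omega\in\mathbb Q[i]$. We can arrange that $z\mapsto A(vz)/\omega$ sends $\overline{W_L}$ into $\Sigma$, and sends $L$ to a point of real part greater than $\kappa'L$. By differentiability, the maps
$$f_k(z)=2^k\big(f(x+2^{-k}vz)-y\big)/\omega$$
have the same two properties for all large $k$. They also fix $0$.

Each $f_k$ is $\eta$-QS from $D_1^k=D_1(x+2^{-k}v\,\cdot,x+2^{-k}v\,\cdot)$ to $D_2^k=D_2(y+2^{-k}\omega\,\cdot,y+2^{-k}\omega\,\cdot)$. For large $k$, the curve $f_k(\partial W_L)$ separates $0$ from $\partial\Sigma$. So if $D_1^k\in\mathcal A(L,t)$, then
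$$D_2^k(0,f_k(L))\le\eta(t)\,D_2^k(0,f_k(\partial W_L))<\tfrac12D_2^k(0,\partial\Sigma),$$
and therefore $D_2^k\in\mathcal B(\lfloor\kappa'L\rfloor)$. Comparing densities in $k$ by (T3) gives
$$\mathbb P_{\gamma_1}[\mathcal A(L,t)]\le\mathbb P_{\gamma_2}[\mathcal B(\lfloor\kappa'L\rfloor)].$$

This holds for all large $L$. Propositions 3.1 and 3.2 give $\kappa'/\xi_2^2\le1/\xi_1^2$, where $\xi_i=\xi(\gamma_i)$. Let $\kappa'\uparrow\kappa$ and take the supremum over $v$:
$$1\le\frac{\|A\|^2}{|\det A|}\le\frac{\xi_2^2}{\xi_1^2}.$$

The same argument applied to $f^{-1}$ at $y$ gives $\xi_2\le\xi_1$. Hence $\xi_1=\xi_2$, so $\gamma_1=\gamma_2$, and $\|Df\|^2=|\det Df|$ almost everywhere. A quasiconformal map with this property is conformal or anticonformal, by Weyl's lemma. ∎

*Proof of Theorem A.* Let $V$ run over a countable exhaustion of $\Omega_i$. By Proposition 4.1 and absolute continuity, almost surely all the metrics $D_{h_i^V}$ are $\gamma_i$-typical. This uses only the two marginal laws.

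By (★), on a small disc around any point of $U$, the given embedding is QS between two of these metrics. Theorem 6.1 applies on each such disc. Since $U$ is connected, the orientation is the same on all of them. ∎

## 7. Proofs of Theorem B and Corollary C

### 7.1 Excluding conformal maps

**Lemma 7.1.** Let $d$ be a random metric on a domain $\Omega$, independent of $h$. Almost surely, no conformal or anticonformal map of a disc in $\Omega$ is QS from $d$ to $D_h$.

*Proof.* Fix an integer $H\geq 1$. Let $K$ be the closed $\frac1{10}$-neighbourhood of $[-1,0]$, and let $W$ be its open $\frac15$-neighbourhood. Let $\mathcal O$ be the set of metrics satisfying
$$H\sup_{z,z'\in K}D(z,z';W)<D\big(\partial B(1,\tfrac1{10}),\partial B(1,\tfrac15)\big).$$
The event $\{D_h\in\mathcal O\}$ is $B(0,2)$-local.

Its probability $q$ is positive. Indeed, take a smooth bump function that vanishes on $W$ and equals $1$ on $B(1,\frac14)$. By (F3), adding a large multiple of it to $h$ makes the event likely. The shifted law is equivalent to the original one, modulo constants.

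If $D\in\mathcal O$, then
$$D(\zeta_0,\zeta_1)>H\,D(\zeta_0,\zeta_{-1})\quad\text{whenever }|\zeta_s-s|<\tfrac1{10}\text{ for }s=-1,0,1.\tag{10}$$

Condition on $d$ and fix a rational point $x\in\Omega$. For large $n$, put $\delta=n^{-3}$ and $z_j=x+10j\delta$ for $1\le j\le n$. Choose signs $e_j$, depending only on $d$, such that
$$d(z_j,z_j+e_j\delta)\le d(z_j,z_j-e_j\delta).\tag{11}$$

For $y,\lambda\in n^{-4}\mathbb Z[i]$ with $|y|\le n$ and $0<|\lambda|\le n$, put $\psi_j(z)=y+\lambda\delta(10j+e_jz)$. The discs $\psi_j(B(0,3))$ are disjoint. By Lemma 2.1,
$$\mathbb P\big[D_h(\psi_j\,\cdot,\psi_j\,\cdot)\notin\mathcal O\text{ for all }j\big]\le(1-q)^{n/p}.$$
There are $O(n^{20})$ pairs $(y,\lambda)$. So almost surely, for all large $n$, every pair has an index $j$ with $D_h(\psi_j\,\cdot,\psi_j\,\cdot)\in\mathcal O$.

Suppose that $f$ is conformal or anticonformal near $x$, and QS with $\eta(1)\le H$. Choose $y$ and $\lambda$ within $n^{-4}$ of $f(x)$ and of the horizontal derivative of $f$ at $x$, which is nonzero. Taylor's theorem gives, uniformly in $j$ and $s\in\{-1,0,1\}$,
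$$f(z_j+se_j\delta)-\psi_j(s)=O(n^{-4})=o(|\lambda|\delta).$$
For large $n$, (10) and (11) now contradict $\eta(1)\le H$. Take the union over the countably many $x$ and $H$. ∎

**Proposition 7.2.** Almost surely, no nonempty open subset of an LQG surface has a QS embedding into an independent LQG surface. Almost surely, every QS embedding of an open subset of an LQG surface into that same surface is the inclusion.

*Proof.* For independent surfaces, we may construct the fields $h_2^V$ independently of $D_1$. By Theorem A and (★), a QS embedding would restrict to a conformal or anticonformal map of a disc that is QS from $D_1$ to some $D_{h_2^V}$. Lemma 7.1 and absolute continuity exclude this.

For the second assertion, first consider $D_h$. Let $B_1,B_2$ be rational discs with disjoint closures. By the Markov property, $h|_{B_i}$ is a zero-boundary GFF plus a harmonic function, and the two zero-boundary fields are independent. The harmonic functions change the metrics in a locally bi-Lipschitz way. So by the first assertion, almost surely no nonempty open subset of $(B_1,D_h)$ has a QS embedding into $(B_2,D_h)$.

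If $f(x)\ne x$, then $f$ maps a neighbourhood of $x$ in some such $B_1$ into some such $B_2$. This proves the assertion for $D_h$. It passes to each $D_{h^V}$ by absolute continuity. It then passes to $D_{\mathsf h}$ by (★), on choosing $V$ to contain both $x$ and $f(x)$. ∎

### 7.2 Finite dilatation

The last lemma combines a Baire category argument with a local form of Väisälä's theorem that weakly QS maps of quasiconvex spaces are QS [Vä].

**Lemma 7.3.** Let $D_i$ be length metrics on planar domains $\Omega_i$, inducing the Euclidean topology. Let $f$ embed an open set $U\subset\Omega_1$ into $\Omega_2$. Outside a meagre set, every point $x$ with $H_f(x)<\infty$ has a neighbourhood on which $f$ is QS.

*Proof.* Write $x'=f(x)$. Let $F_n$ be the set of $x\in U$ such that, for all $y,z\in U$,
$$D_1(x,y)<D_1(x,z)<1/n\quad\Longrightarrow\quad D_2(x',y')\le nD_2(x',z').\tag{12}$$
The sets $F_n$ are closed in $U$ and cover $\{H_f<\infty\}$. Their boundaries are nowhere dense. So it suffices to show that $f$ is QS near each interior point of $F_n$.

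Take an open neighbourhood $V\subset F_n$ of such a point, of $D_1$-diameter less than $1/n$. The set $f(V)$ is open, by invariance of domain. Call a path *short* if its length is at most twice the distance between its ends. Choose a smaller neighbourhood $V_0$ such that short paths with ends in $V_0$ stay in $V$, and short paths with ends in $f(V_0)$ stay in $f(V)$. Let $x,y,z\in V_0$ be distinct, and put $r=D_1(x,z)$ and $t=D_1(x,y)/r$.

Along a short path from $x$ to $y$, choose points $x=x_0,\dots,x_m=y$. We can arrange that the steps $D_1(x_{i-1},x_i)$ are strictly decreasing and less than $r$, and that all but the last exceed $r/2$. Then $m\le4t+1$. By (12) and induction, $D_2(x_{i-1}',x_i')\le n^iD_2(x',z')$. Hence
$$D_2(x',y')\le(4t+1)\,n^{4t+1}D_2(x',z').$$

Now suppose that $t<3^{-k}$ for some $k\geq 1$. Take a short path from $x'$ to $z'$. For $0\le i\le k$, let $z_i$ be the first point of its preimage at distance $3^{-i}r$ from $x$. For $i\ge1$ we have $D_1(x,y)<D_1(x,z_i)<D_1(z_i,z_{i-1})$. Applying (12) at $x$ and at $z_i$ gives $D_2(x',y')\le n^2D_2(z_i',z_{i-1}')$. Summing along the path,
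$$D_2(x',y')\le(2n^2/k)\,D_2(x',z').$$

So $D_2(x',y')/D_2(x',z')$ is bounded by a locally bounded function of $t$ that tends to $0$ with $t$. Such a function is dominated by a homeomorphism of $[0,\infty)$. ∎

*Proof of Theorem B.* In part 1, Theorem A and Proposition 7.2 show that $f$ is QS on no nonempty open set. In part 2, Proposition 7.2 shows that $f$ is QS on no nonempty open subset of $\{f(x)\neq x\}$. Lemma 7.3 gives both conclusions. ∎

*Proof of Corollary C.* Remove the marked points of the source and the preimages of the marked points of the target. What remains is connected. By Theorem A, applied locally, a QS homeomorphism is conformal or anticonformal there. Isolated points are removable, which gives part 1. Since $H_f(x)$ depends only on the germs of $f$ and of the two metrics, parts 2 and 3 follow from Theorem B. ∎

## References

[AFS] M. Ang, H. Falconet, X. Sun, *Volume of metric balls in Liouville quantum gravity*, Electron. J. Probab. 25 (2020).

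[AIM] K. Astala, T. Iwaniec, G. Martin, *Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane*, Princeton, 2009.

[BGS] J. Borga, E. Gwynne, X. Sun, *Permutons, meanders, and SLE-decorated Liouville quantum gravity*, J. Eur. Math. Soc. (2025).

[CDP] W.-K. Chen, N. Dafnis, G. Paouris, *Improved Hölder and reverse Hölder inequalities for Gaussian random vectors*, Adv. Math. 280 (2015).

[DDDF] J. Ding, J. Dubédat, A. Dunlap, H. Falconet, *Tightness of Liouville first passage percolation for γ∈(0,2)*, Publ. Math. IHÉS 132 (2020).

[DFGPS] J. Dubédat, H. Falconet, E. Gwynne, J. Pfeffer, X. Sun, *Weak LQG metrics and Liouville first passage percolation*, Probab. Theory Related Fields 178 (2020).

[DG1] J. Ding, E. Gwynne, *Uniqueness of the critical and supercritical Liouville quantum gravity metrics*, arXiv:2110.00177.

[DG2] J. Ding, E. Gwynne, *The critical Liouville quantum gravity metric induces the Euclidean topology*, arXiv:2108.12067.

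[GM] E. Gwynne, J. Miller, *Existence and uniqueness of the Liouville quantum gravity metric for γ∈(0,2)*, Invent. Math. 223 (2021).

[GMS] E. Gwynne, J. Miller, S. Sheffield, *The Tutte embedding of the Poisson–Voronoi tessellation of the Brownian disk converges to √(8/3)-Liouville quantum gravity*, Comm. Math. Phys. 374 (2020).

[GS] E. Gwynne, J. Sung, *The Minkowski content measure for the Liouville quantum gravity metric*, arXiv:2211.04701.

[He] J. Heinonen, *Lectures on Analysis on Metric Spaces*, Springer, 2001.

[HK] J. Heinonen, P. Koskela, *Definitions of quasiconformality*, Invent. Math. 120 (1995).

[Hu] L. Hughes, *Liouville quantum gravity metrics are not doubling*, Electron. Commun. Probab. 29 (2024).

[KK] S. Kallunki, P. Koskela, *Exceptional sets for the definition of quasiconformality*, Amer. J. Math. 122 (2000).

[MS] J. Miller, S. Sheffield, *Liouville quantum gravity and the Brownian map I, II, III*, Invent. Math. 219 (2020); Ann. Probab. 49 (2021); Probab. Theory Related Fields 179 (2021).

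[MT] J. Miller, Y. Tian, *Quasisymmetric rigidity of the Brownian sphere*, arXiv:2606.10973.

[MT2] J. Miller, Y. Tian, *The conformal dimension of the Brownian sphere is two*, arXiv:2603.24473.

[Pf] J. Pfeffer, *Weak Liouville quantum gravity metrics with matter central charge c∈(−∞,25)*, arXiv:2104.04020.

[Tr] S. Troscheit, *On quasisymmetric embeddings of the Brownian map and continuum trees*, Probab. Theory Related Fields 179 (2021).

[Vä] J. Väisälä, *The free quasiworld*, Banach Center Publ. 48 (1999).
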